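\documentclass[oneside]{amsart}
\usepackage[letterpaper, total={6.5in, 8.5in}]{geometry}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Lagrangian chaos on surfaces]{Lagrangian chaos and universality for ideal fluids on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
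We study the particle motion of smooth, time-periodic, unforced solutions of the two-dimensional Euler equations. We prove that every orientation- and area-preserving diffeomorphism of the disc is the restriction, to an invariant disc, of the period map of such a solution for a nearly flat metric. We also prove that there are metrics on the two-torus, arbitrarily $C^\infty$-close to the flat one, which carry Euler flows with positive metric entropy.
\end{abstract}

\maketitle

\section{Introduction}
An ideal fluid filling an oriented Riemannian surface $(M,g)$, and left to itself, moves according to the Euler equations:
\begin{equation}\label{Euler}
\begin{cases}
\partial_t u+\nabla_u u=-\nabla p\\
\operatorname{div}u=0.
\end{cases}
\end{equation}
If $M$ has a boundary, then the boundary is at rest and $u$ is tangent to it. Since the work of Arnold \cite{arnold}, the flow $\gamma(t)$ of a solution has been regarded as a geodesic in the group of area-preserving diffeomorphisms of $M$. One would like to know how complicated the diffeomorphisms along such a geodesic can be.

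When $u$ is $2\pi$-periodic in time, the motion of the particles is described by the iterates of the \emph{period map} $\eta=\gamma(2\pi)$. We say that $u$ has \emph{positive metric entropy} if
\[
\limsup_{n\to\infty}\frac1n\log\abs{D\eta^n(x)}>0
\]
for all $x$ in a set of positive area. On a compact surface this is equivalent, by Pesin's formula \cite{pesin}, to positivity of the Kolmogorov--Sinai entropy of $\eta$ with respect to area. It is much stronger than the presence of a horseshoe, which has zero area.

Time-periodic stirring has been a standard model of chaotic advection since Aref \cite{aref}. For solutions of \eqref{Euler}, however, there is a serious constraint: the vorticity is a first integral of $\eta$. Boyland \cite{boyland} deduced that, in a planar region, even the topological entropy vanishes if the vorticity is generic, or analytic and non-constant. This leads to the following question. \textit{Can an unforced two-dimensional ideal fluid, on a fixed surface, have positive metric entropy? More generally, which area-preserving dynamics can its particles perform?} We answer the first question in the affirmative, and we show that every dynamics on the disc occurs.

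Earlier examples of Lagrangian chaos rely on an outside agent or on a third dimension. Boyland \cite{boyland} obtained positive topological entropy by moving the boundary of the fluid. Bedrossian, Blumenthal and Punshon-Smith \cite{bbp} obtained positive Lyapunov exponents for the randomly forced Navier--Stokes equations. In three dimensions, Cardona, Miranda, Peralta-Salas and Presas \cite{cmpp} realised area-preserving maps of the disc as return maps of steady flows for adapted metrics. Berger, Florio and Peralta-Salas \cite{bfp} proved an approximate version of this for Euclidean Beltrami fields, and posed the problem of positive metric entropy for those fields. Steady flows on a surface have zero entropy, and we know of no previous unforced solution of \eqref{Euler} with positive metric entropy on any fixed smooth surface.

To state our results, let $g_0$ be a smooth metric on $M$ which is flat on a non-empty open set $U$ in the interior of $M$. For instance, $M$ may be the flat torus, the plane or a planar domain, and $U$ may be as small as we please. We call a smooth metric \emph{admissible} if it has the form $\rho g_0$ with $\rho-1$ compactly supported in $U$.

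\begin{theorem}\label{entropy theorem}
Every $C^\infty$-neighbourhood of $g_0$ contains an admissible metric for which \eqref{Euler} has a smooth time-periodic solution, compactly supported in $U$, with positive metric entropy.
\end{theorem}

Let $\DD$ be the closed unit disc, and let $\D_\mu(\DD)$ be the group of its smooth orientation- and area-preserving diffeomorphisms. We say that a pair $(g,u)$ \emph{realises} $f\in\D_\mu(\DD)$ if $u$ is a smooth $2\pi$-periodic solution of \eqref{Euler} for the metric $g$, and there is a smooth embedding $\iota:\DD\to M$ with constant Jacobian such that $\eta\circ\iota=\iota\circ f$.

\begin{theorem}\label{universality theorem}
Let $f\in\D_\mu(\DD)$ and $0<\alpha<1$. Then $f$ is realised by pairs $(g,u)$ in which $u$ is compactly supported in $U$ and $g$ is admissible and arbitrarily $C^\alpha$-close to $g_0$.
\end{theorem}

\begin{theorem}\label{local theorem}
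There is a $2\pi$-periodic solution $\bar u$ of \eqref{Euler} for $g_0$ with the following property. Given a $C^\infty$-neighbourhood of $(g_0,\bar u)$, every $f\in\D_\mu(\DD)$ sufficiently $C^\infty$-close to the identity is realised by a pair $(g,u)$ in that neighbourhood, with $g$ admissible and $u$ compactly supported in $U$.
\end{theorem}

Applying Theorem \ref{universality theorem} to Katok's map \cite{katok}, we obtain an Euler flow whose period map is Bernoulli on an invariant disc, with non-zero Lyapunov exponents almost everywhere on it. In particular, a passive scalar placed in that disc is completely mixed within it. Moreover, any metric can be made flat near a point by a $C^{1,\alpha}$-small change. Hence on every oriented surface the metrics carrying Euler flows of positive metric entropy are $C^{1,\alpha}$-dense.

We do not prove Theorem \ref{entropy theorem} for the exactly flat metric. Section \ref{flat} describes an obstruction which is specific to that case.

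The starting point of the proofs is that, inside a region of constant vorticity, the metric and the stream function can be changed together without affecting the fluid anywhere else. The change is described by a function of position alone. Its first-order effect on the period map is an integral along particle paths. For a suitable explicit solution, the direction in which this integral acts turns through a full circle, and the resulting operator has a right inverse. We then apply the Nash--Moser theorem.

The use of that theorem together with a ray transform goes back to Guillemin \cite{guillemin}. The idea of realising the maps of Berger and Turaev \cite{bt} as return maps appears in the work of Burago, Chen and Ivanov \cite{bci}. For Riemannian geodesic flows the two were recently combined by Liu, Liu, Ures and Zhang \cite{lluz}; see also \cite{richness,bernoulli}. Our inversion of the linearised operator is a filtered backprojection in the manner of Beylkin \cite{beylkin}.

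The paper proceeds as follows. Section \ref{background} collects the facts we need about disc maps and tame maps. In Section \ref{flows} we construct the family of Euler flows. Section \ref{main} contains the proofs of the three theorems, and Section \ref{flat} concerns the flat metric.

\section{Area-Preserving Maps and Tame Maps}\label{background}
We write $B_r$ for the open disc of radius $r$ about the origin of $\R^2=\mathbb C$. For a compact planar domain $Q$ with smooth boundary, $C_0^\infty(Q)$ denotes the smooth functions on $\R^2$ supported in $Q$.

\subsection{Diffeomorphisms of the Disc}
With its $C^\infty$ topology, $\D_\mu(\DD)$ is a connected topological group; this follows from Smale's theorem \cite{smale} and Moser's argument, cf. \cite{em}. It is therefore generated by every neighbourhood of the identity. We will use the following solution of a conjecture of Herman.

\begin{theorem}[{\cite[Theorem A]{bt}}]\label{berger turaev}
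Every $C^\infty$-neighbourhood of the identity in $\D_\mu(\DD)$ contains a map whose maximal Lyapunov exponent is positive on a set of positive area.
\end{theorem}

We say that $S\in C^\infty(\overline B_2)$ \emph{generates} a map $P$ if
\begin{equation}\label{generating}
P\big(q_1,\,q_2+\partial_1S(q)\big)=\big(q_1+\partial_2S(q),\,q_2\big)\qquad\text{for all }q\in\overline B_2.
\end{equation}

\begin{lemma}\label{generating lemma}
To each $f\in\D_\mu(\DD)$ near the identity one can associate $S_f\in C^\infty(\overline B_2)$ such that $S_f\to0$ as $f\to\mathrm{id}$, and every map generated by $S_f$ agrees with $f$ on $\DD$.
\end{lemma}
\begin{proof}
Write $f=(f^1,f^2)$. Since $f$ preserves $dx_1\wedge dx_2$, the form $(x_2-f^2)\,dx_1+(f^1-x_1)\,df^2$ is closed on $\DD$. Let $\Sigma$ be its primitive vanishing at the origin, and let $\pi_f(x)=(x_1,f^2(x))$. Using a continuous linear extension operator \cite{seeley}, we extend $\Sigma$ and $\pi_f-\mathrm{id}$ to functions compactly supported in $B_2$. For $f$ near the identity, $\pi_f$ is then a diffeomorphism of $\overline B_2$. Set $S_f=\Sigma\circ\pi_f^{-1}$. If $x\in\DD$ and $q=\pi_f(x)$, then $\partial_1S_f(q)=x_2-q_2$ and $\partial_2S_f(q)=f^1(x)-q_1$. Thus \eqref{generating} reads $P(x)=f(x)$.
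\end{proof}

\subsection{Tame Maps}
We use the terminology of Hamilton \cite[Part II]{hamilton}. The spaces $\R^n$, $C^\infty(Q)$ and $C_0^\infty(Q)$, and their products, are tame Fr\'echet spaces. On compact domains, the following standard operations are smooth tame maps: differentiation, integration, multiplication, division by a nowhere vanishing function, composition, inversion of diffeomorphisms, and passage from a time-dependent vector field to its flow. For the last of these, the estimates come from differentiating the ordinary differential equation and using Gr\"onwall's inequality and interpolation. Seeley's extension operator is a tame linear map.

\begin{theorem}[{\cite[Theorem III.1.1.3]{hamilton}}]\label{nash moser}
Let $\mathcal P$ be a smooth tame map from an open subset of a tame Fr\'echet space to another tame Fr\'echet space. If $D\mathcal P$ has a smooth tame family of right inverses, then $\mathcal P$ is locally surjective near every point.
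\end{theorem}

The hypothesis passes to open subsets of the domain, so such a map $\mathcal P$ is open.

\section{Euler Flows and Conformal Changes of Metric}\label{flows}
Multiplying a metric by a constant does not change the velocity fields which solve \eqref{Euler}. We may therefore assume that $U$ contains an isometric copy of $B_9$, with complex coordinate $z$ and Euclidean area form $dA$. Everything we construct is supported in this disc.

Let $g=\rho g_0$, with area form $\mu=\rho\,dA$. A stream function $\psi(t,z)$ with compact support in $B_9$ defines the divergence-free field $u=\rho^{-1}\nabla^\perp\psi$, where $\nabla^\perp=(-\partial_2,\partial_1)$. The Hodge star on one-forms is conformally invariant, and we have:
\[
u^\flat=\star d\psi,\qquad \iota_u\mu=-d\psi,\qquad du^\flat=\omega\mu,\qquad\omega=\rho^{-1}\Delta\psi.
\]
Here $\Delta=\partial_1^2+\partial_2^2$. The first equation in \eqref{Euler} is equivalent to $\partial_tu^\flat+\iota_udu^\flat=-d(p+\frac12\abs u_g^2)$. Hence $u$ is a solution if and only if the one-form
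\begin{equation}\label{euler form}
\star d\,\partial_t\psi-\omega\,d\psi
\end{equation}
is exact at each time. This form has compact support in $B_9$, so it is exact on $M$ as soon as it is closed. Closedness is the vorticity equation $\partial_t\omega+u\cdot\nabla\omega=0$.

\subsection{An Explicit Periodic Flow}
We place an off-centre radial vortex in the rigidly rotating core of a larger one. Locally radial solutions of this type are well known, cf. \cite{cf,efr}. Fix smooth functions $\zeta_1,\zeta_2$ on $[0,\infty)$ such that $\zeta_1=1$ on $[0,7]$, $\zeta_1=0$ on $[8,\infty)$, $\zeta_2=1$ on $[0,4]$ and $\zeta_2=0$ on $[5,\infty)$. For an integer $\kappa\geq1$, set $\sigma=\kappa+1$ and
\[
\bar\psi(t,z)=-\int_{\abs z}^\infty r\zeta_1(r)\,dr-\kappa\int_{\abs{z-e^{it}}}^\infty r\zeta_2(r)\,dr.
\]

\begin{lemma}\label{base flow}
The field $\bar u=\nabla^\perp\bar\psi$ is a $2\pi$-periodic solution of \eqref{Euler} for $g_0$. Its vorticity equals $2\sigma$ on $B_3$ at all times. For $\abs w<1$, the curve $t\mapsto e^{it}+e^{i\sigma t}w$ is a particle path.
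\end{lemma}
\begin{proof}
We have $\bar u=i\zeta_1(\abs z)z+i\kappa\zeta_2(\abs{z-e^{it}})(z-e^{it})$. On $\{\abs z>6\}$ this is a steady radial flow. On $B_7$ the vorticity is a function of $\abs{z-e^{it}}$, and
\[
\bar u-\tfrac{d}{dt}e^{it}=i\big(1+\kappa\zeta_2(\abs{z-e^{it}})\big)(z-e^{it}).
\]
The right side is perpendicular to $z-e^{it}$, so the vorticity is transported. On $B_3$ it equals $i\sigma(z-e^{it})$, which gives the remaining claims.
\end{proof}

\subsection{Changing the Metric}
The next observation provides the freedom on which the whole argument depends.

\begin{lemma}\label{change of metric}
Let $\phi\in C_c^\infty(B_3)$ be such that $\rho=1+\frac1{2\sigma}\Delta\phi$ is positive. Then
\[
u_\phi=\rho^{-1}\nabla^\perp(\bar\psi+\phi)
\]
is a $2\pi$-periodic solution of \eqref{Euler} for the admissible metric $g_\phi=\rho g_0$.
\end{lemma}
\begin{proof}
On $B_3$ the vorticity of $u_\phi$ with respect to $g_\phi$ is $\rho^{-1}(2\sigma+\Delta\phi)=2\sigma$. Outside the support of $\phi$ nothing has changed. Thus $u_\phi$ and $\bar u$ have the same vorticity function. Since $\phi$ does not depend on time, replacing $\bar\psi$ by $\bar\psi+\phi$ changes \eqref{euler form} by the exact form $-2\sigma\,d\phi$.
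\end{proof}

It is convenient to describe the particle paths in space-time. With $d$ now the differential in $(t,z)$, the identity $\iota_u\mu=-d_z\psi$ shows that $\partial_t+u_\phi$ spans the kernel of the two-form
\begin{equation}\label{space-time form}
\Omega_\phi=\rho\,dA-d(\bar\psi+\phi)\wedge dt=\Omega_0+d\Big(\frac1{2\sigma}\star d\phi-\phi\,dt\Big),
\end{equation}
where $\star$ is still the planar Hodge star.

\section{Main Results}\label{main}
We will follow the particles which start in a disc of small radius $\eps$ about $z=1$. By Lemma \ref{base flow}, their paths under $\bar u$ are
\[
Z(t,x)=e^{it}\big(1+\eps e^{i\kappa t}x\big),\qquad x\in\overline B_6.
\]
We use $(t,x)$ as coordinates on a tube in space-time. In these coordinates $\Omega_0=\eps^2dx_1\wedge dx_2$, since $\partial_t$ lies in its kernel and $Z(t,\cdot)$ has Jacobian $\eps^2$.

Let $I=[\frac\pi4,\frac{7\pi}4]$ and $J=[\frac\pi8,\frac{15\pi}8]$. Fix a closed disc $Q$ with smooth boundary such that $I\times[-6,6]\subset Q\subset J\times[-7,7]$, and put $\HH=C_0^\infty(Q)$. We divide the plane into $\kappa$ equal sectors. In the sector with index $j\in\{0,\dots,\kappa-1\}$ we use the variables
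\[
s=\kappa\arg z-2\pi j\in(0,2\pi),\qquad y=\frac{\abs z-1}{\eps},\qquad\tau=\kappa t-2\pi j,
\]
and, given $h\in\HH$, we consider the function supported in that sector:
\begin{equation}\label{ansatz}
\phi=2\sigma\kappa\eps^3h(s,y).
\end{equation}
Write $\nu=\kappa\eps$. The corresponding conformal factor is
\begin{equation}\label{conformal factor}
\rho=1+\nu\Big(h_{yy}+\frac{\eps h_y}{1+\eps y}+\frac{\nu^2h_{ss}}{(1+\eps y)^2}\Big).
\end{equation}
At the point $Z(t,x)$ we have
\begin{equation}\label{sy}
s=\tau+\nu\,\frac{\arg(1+\eps e^{i\tau}x)}{\eps},\qquad y=\frac{\abs{1+\eps e^{i\tau}x}-1}{\eps}.
\end{equation}
In polar coordinates $\star d\phi=r\phi_r\,d\vartheta-r^{-1}\phi_\vartheta\,dr$. Substituting \eqref{ansatz} into \eqref{space-time form} gives
\begin{equation}\label{reduced form}
\eps^{-2}\Omega_\phi=dx_1\wedge dx_2+d\beta_c[h],\qquad
\beta_c[h]=(1+\eps y)h_y\,ds-\frac{\nu^2}{1+\eps y}h_s\,dy-2(\eps+\nu)h\,d\tau,
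\end{equation}
where $c=(\eps,\nu)$.

The formulas \eqref{sy} and \eqref{reduced form} do not involve $j$, and they involve $\kappa$ only through $\nu$. They also extend smoothly to $\eps=0$. We may thus regard $c$ as a free parameter near the origin of $\R^2$, and $\beta_c[h]$ as a one-form on $[0,2\pi]\times\overline B_6$. For $c=0$ we have
\[
s=\tau,\qquad y=x\cdot n(\tau),\qquad\text{where } n(\tau)=(\cos\tau,-\sin\tau).
\]

Let $\OO$ be a small open neighbourhood of the origin in $\R^2\times\HH$, which we will shrink finitely many times. We arrange that, for $(c,h)\in\OO$, we have $\abs\eps<\frac1{14}$, $\norm h_{C^3}\leq1$ and $\abs{s-\tau}<\frac\pi{16}$, and that \eqref{conformal factor} is positive. Then $\beta_c[h]$ vanishes near $\tau=0$ and $\tau=2\pi$.

After shrinking $\OO$, the kernel of $dx_1\wedge dx_2+d\beta_c[h]$ is spanned by a vector field $\partial_\tau+X$. Here $X$ is a smooth tame function of $(c,h)$ which vanishes when $h=0$. We may assume that the integral curves starting in $\overline B_5$ remain in $B_6$. Following them from $\tau=0$ to $\tau=2\pi$ defines a map $P_{c,h}:\overline B_5\to B_6$.

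\begin{lemma}\label{gluing}
Let $\kappa\geq1$, $\eps>0$ and $c=(\eps,\kappa\eps)$. Suppose that $(c,h_j)\in\OO$ and $P_{c,h_j}|_\DD=f_j\in\D_\mu(\DD)$ for $0\leq j<\kappa$. Let $\phi$ be given by \eqref{ansatz}, with $h=h_j$ in the sector of index $j$. Then $(g_\phi,u_\phi)$ realises $f_{\kappa-1}\circ\dots\circ f_0$.
\end{lemma}
\begin{proof}
The $\kappa$ pieces of $\phi$ have disjoint supports in $B_3$, so $\rho>0$ and Lemma \ref{change of metric} applies. Put $t_j=2\pi j/\kappa$. Since $\abs{s-\tau}<\frac\pi{16}$, for $t\in[t_j,t_{j+1}]$ the set $Z(t,\overline B_6)$ meets no piece other than the one of index $j$. By \eqref{reduced form}, the particle which is at $Z(t_j,x)$ at time $t_j$, with $x\in\DD$, is at $Z(t_{j+1},f_j(x))$ at time $t_{j+1}$. Finally, $Z(0,x)=Z(2\pi,x)=1+\eps x$, and $\rho=1$ at these points. We take $\iota(x)=1+\eps x$.
\end{proof}

It remains to prescribe $P_{c,h}$. We first compute the derivative of its generating function.

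\begin{lemma}\label{linearisation}
If $\OO$ is small enough, there is a smooth tame map $\OO\ni(c,h)\mapsto S_{c,h}\in C^\infty(\overline B_2)$ such that $S_{c,h}$ generates $P_{c,h}$ and $S_{c,0}=0$. Its derivative with respect to $h$, in the direction $v\in\HH$, is the restriction to $\overline B_2$ of
\begin{equation}\label{ray transform}
Rv(q)=\int_J\Big(A(s,q)\,v_y\big(s,F(s,q)\big)+B(s,q)\,v\big(s,F(s,q)\big)\Big)\,ds.
\end{equation}
Here $F,A,B\in C^\infty(J\times\overline B_4)$ are smooth tame functions of $(c,h)$, and at $(c,h)=(0,0)$ they are
\begin{equation}\label{model}
F=q\cdot n(s),\qquad A=1,\qquad B=0.
\end{equation}
\end{lemma}
\begin{proof}
The map $x\mapsto(x_1,P^2_{c,h}(x))$, where $P^2_{c,h}$ is the second component, is $C^1$-close to the identity. So for each $q\in\overline B_4$ there is a unique integral curve $\Gamma_q(\tau)=(\tau,x(\tau))$ starting in $\overline B_5$ with $x_1(0)=q_1$ and $x_2(2\pi)=q_2$. It is a smooth tame function of $(c,h)$. Let $\Lambda=x_1\,dx_2+\beta_c[h]$ and define:
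\[
S_{c,h}(q)=\int_{\Gamma_q}\Lambda+q_1x_2(0)-q_1q_2.
\]
This vanishes when $h=0$. The curve $\Gamma_q$ is tangent to the kernel of $d\Lambda$, and $\beta_c[h]$ vanishes near its ends. Therefore, under variations $\dot q$ of $q$ and $v$ of $h$, the integral varies by
\[
\int_{\Gamma_q}\beta_c[v]+x_1(2\pi)\dot q_2-q_1\dot x_2(0),
\]
where $\dot x_2(0)$ is the variation of $x_2(0)$. The last term cancels against the variation of $q_1x_2(0)$, and we obtain
\[
\dot S=\int_{\Gamma_q}\beta_c[v]+\big(x_2(0)-q_2\big)\dot q_1+\big(x_1(2\pi)-q_1\big)\dot q_2.
\]
Taking $v=0$ gives \eqref{generating}. Taking $\dot q=0$ identifies the derivative in $h$ with $\int_{\Gamma_q}\beta_c[v]$.

Along $\Gamma_q$ the derivative $ds/d\tau$ is close to $1$. For $s\in J$ we can therefore write $y=F(s,q)$ and $\tau=T(s,q)$ on this curve. We insert
\[
v_s(s,F)=\frac{d}{ds}\big[v(s,F)\big]-F_s\,v_y(s,F)
\]
into \eqref{reduced form} and integrate by parts. There are no boundary terms, and the result is \eqref{ray transform} with
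\[
A=1+\eps F+\frac{\nu^2F_s^2}{1+\eps F},\qquad B=\nu^2\,\partial_s\Big(\frac{F_s}{1+\eps F}\Big)-2(\eps+\nu)T_s.
\]
At $(c,h)=(0,0)$ we have $x(\tau)\equiv q$, which gives \eqref{model}.
\end{proof}

\subsection{Inverting the Linearisation}
For the data \eqref{model}, the contribution of a single value of $s$ to \eqref{ray transform} is a function of $q\cdot n(s)$ alone. But $n(s)$ turns through an angle greater than $\pi$ as $s$ runs over $I$, so every frequency direction is reached. We now show that this suffices for nearby data as well.

\begin{proposition}\label{right inverse}
There is a $\delta>0$ such that, for $(F,A,B)$ within $\delta$ of \eqref{model} in $C^8(J\times\overline B_4)$, there is a smooth tame family of linear maps $G:C^\infty(\overline B_2)\to\HH$ with $RG\varphi=\varphi$ on $\overline B_2$ for all $\varphi$.
\end{proposition}
\begin{proof}
We first define an approximate inverse $W$. We then write $RW$ as the identity plus an error, and lastly we remove the error with tame estimates.

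\medskip
\noindent\emph{Step 1: the approximate inverse.} Choose the following cutoffs:
\begin{itemize}
\item $\chi\in C_c^\infty(B_3)$ with $\chi=1$ on $\overline B_2$;
\item $\zeta\in C_c^\infty((-6,6))$ with $\zeta=1$ on $[-5,5]$;
\item $m\in C_c^\infty(\R)$, supported in $I$, with $\sum_{j\in\Z}m(s+j\pi)=1$.
\end{itemize}
The last choice is possible because $\abs I>\pi$. For $w\in C_0^\infty(\overline B_3)$ set
\begin{equation}\label{backprojection}
Ww(s,y)=\frac{m(s)\zeta(y)}{4\pi^2i}\int_\R\sgn(\lambda)\,e^{i\lambda y}\Big(\int e^{-i\lambda F(s,q')}\chi(q')w(q')\,dq'\Big)\,d\lambda.
\end{equation}
To see that this is a smooth tame family, take $\chi_1\in C_c^\infty(B_4)$ equal to $1$ on $B_3$ and let
\[
\Phi_s(q)=\Big(q\cdot n(s)+\chi_1(q)\big(F(s,q)-q\cdot n(s)\big),\ q\cdot n(s)^\perp\Big).
\]
For small $\delta$ this is a diffeomorphism of $\R^2$ which is a rotation outside $B_4$. The inner integral in \eqref{backprojection} is the Fourier transform in $y$ of the smooth, compactly supported function
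\[
w_F(s,y)=\int_\R\Big(\frac{\chi w}{\det D\Phi_s}\Big)\big(\Phi_s^{-1}(y,y')\big)\,dy'.
\]
So $Ww$ is $\frac1{2\pi}m\zeta$ times the Hilbert transform of $w_F$ in $y$. The Hilbert transform is bounded on every $H^r$. Thus $Ww\in\HH$, and it is a smooth tame function of $(F,w)$.

\medskip
\noindent\emph{Step 2: the composition.} We may assume $\abs F<5$, so that $\zeta$ plays no role in $RW$. For $q\in B_3$,
\begin{equation}\label{composition}
RWw(q)=\frac1{4\pi^2}\int_J\int_\R\int e^{i\lambda(F(s,q)-F(s,q'))}m(s)\big(A\abs\lambda-iB\sgn\lambda\big)\chi(q')w(q')\,dq'\,d\lambda\,ds,
\end{equation}
with $A$ and $B$ evaluated at $(s,q)$. We linearise the phase by Kuranishi's device:
\[
F(s,q)-F(s,q')=(q-q')\cdot\int_0^1\nabla_qF\big(s,q'+r(q-q')\big)\,dr=\varrho\,n(\theta)\cdot(q-q').
\]
Here $\varrho$ and $\theta$ are smooth real functions of $(s,q,q')$, close in $C^7$ to $1$ and to $s$ respectively. For fixed $q,q'$ we can therefore use $\theta$ as a variable in place of $s$. Define
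\[
a(\theta,q,q')=\frac{mA}{\varrho^2\,\partial_s\theta},\qquad b(\theta,q,q')=\frac{-imB}{\varrho\,\partial_s\theta},
\]
extended by zero to all $\theta\in\R$. They are supported in a fixed $\theta$-interval.

We now substitute $\xi=\lambda\varrho\,n(\theta)$. A given vector $\xi=\abs\xi n(\theta)$ arises from each of the angles $\theta+j\pi$, with $\sgn\lambda=(-1)^j$. It follows that
\begin{equation}\label{identity plus error}
\chi RWw=\chi^2w+K_kw,
\end{equation}
where $k=(k_0,k_1)$ and
\begin{gather*}
K_kw(q)=\frac1{4\pi^2}\int\!\!\int e^{i(q-q')\cdot\xi}\Big(k_0(\theta,q,q')+\frac{k_1(\theta,q,q')}{\abs\xi}\Big)w(q')\,dq'\,d\xi,\\
k_0=\chi(q)\chi(q')\Big(\sum_ja(\theta+j\pi,q,q')-1\Big),\qquad k_1=\chi(q)\chi(q')\sum_j(-1)^jb(\theta+j\pi,q,q').
\end{gather*}

To justify the change of variables, insert the factor $e^{-r\lambda^2}$, $r>0$, in \eqref{composition}. The integral then converges absolutely. After the substitution this factor becomes $e^{-r\abs\xi^2/\varrho^2}$, whose derivatives in $q'$ are bounded uniformly in $r$ and $\xi$. Integration by parts in $q'$ shows that the $q'$-integral decays rapidly in $\lambda$ before the substitution, and in $\xi$ after it, uniformly in $r$. We may therefore let $r\to0$ on both sides.

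The amplitude $k$ is a smooth function on $(\R/2\pi\Z)\times\R^2\times\R^2$, supported in $\abs q,\abs{q'}\leq3$. It is a smooth tame function of $(F,A,B)$. For the data \eqref{model} we have $a=m$ and $b=0$, so $k=0$ by the choice of $m$. Consequently $\norm k_{C^5}$ is as small as we wish when $\delta$ is small.

\medskip
\noindent\emph{Step 3: tame estimates.} Let $k$ be any smooth amplitude with the support just described. Its Fourier transform in $(q,q')$, with dual variables $(\alpha,\alpha')\in\R^4$, is bounded by $C\norm k_{C^5}(1+\abs\alpha+\abs{\alpha'})^{-5}$, uniformly in $\theta$. Hence $K_k$ is an integral over $(\alpha,\alpha')$ of operators
\[
1_{B_3}\,e^{i\alpha\cdot q}\,\ell_{\alpha,\alpha'}(D)\,e^{i\alpha'\cdot q'}\,1_{B_3},\qquad
\abs{\ell_{\alpha,\alpha'}(\xi)}\leq\frac{C\norm k_{C^5}\,(1+\abs\xi^{-1})}{(1+\abs\alpha+\abs{\alpha'})^5}.
\]
The part of the multiplier with $\abs\xi\geq1$ is bounded on $L^2$. The part with $\abs\xi<1$ maps $L^1$ to $L^\infty$, because $\abs\xi^{-1}$ is locally integrable in the plane. Thus
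\[
\norm{K_kw}_{L^2}\leq C_0\norm k_{C^5}\norm w_{L^2}.
\]
Integration by parts gives $\partial_jK_kw=K_k\partial_jw+K_{(\partial_{q_j}+\partial_{q'_j})k}\,w$. Writing $\norm w_r$ for the sum of the $L^2(\R^2)$ norms of the derivatives of $w$ of order at most $r$, we deduce:
\begin{equation}\label{tame estimate}
\norm{K_kw}_r\leq C_0\norm k_{C^5}\norm w_r+C_r\sum_{j=1}^r\norm k_{C^{5+j}}\norm w_{r-j}.
\end{equation}
The constant $C_0$ is independent of $r$. We choose $\delta$ so that $C_0\norm k_{C^5}\leq\frac12$.

For each $r$, weight the derivatives of order $j$ by the $j$th power of a sufficiently small number. In this equivalent norm on $H^r$, the operator $K_k$ has norm at most $\frac34$. So $1+K_k$ is invertible on every $H^r$. Since $K_kw$ is always supported in $\overline B_3$, it is also invertible on $C_0^\infty(\overline B_3)$.

If $(1+K_k)w=\varphi$, then we absorb the first term on the right of \eqref{tame estimate}. Induction on $r$ and the interpolation inequalities
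\[
\norm k_{C^{5+j}}\norm k_{C^{5+r-j}}\lesssim\norm k_{C^5}\norm k_{C^{5+r}},\qquad
\norm k_{C^{5+j}}\norm\varphi_{r-j}\lesssim\norm k_{C^5}\norm\varphi_r+\norm k_{C^{5+r}}\norm\varphi_0
\]
then yield
\[
\norm w_r\leq C_r'\big(\norm\varphi_r+\norm k_{C^{5+r}}\norm\varphi_0\big).
\]
By the resolvent identity, $(1+K_k)^{-1}$ depends continuously on $k$, and its derivative in the direction $\dot k$ is $-(1+K_k)^{-1}K_{\dot k}(1+K_k)^{-1}$. Together with \eqref{tame estimate}, this shows that it is a smooth tame family.

Finally, let $E:C^\infty(\overline B_2)\to C_0^\infty(\overline B_3)$ be a tame linear extension operator, and put
\[
G=W(1+K_k)^{-1}E.
\]
Since $\chi=1$ on $\overline B_2$, the identity \eqref{identity plus error} gives $RG\varphi=E\varphi=\varphi$ there.
\end{proof}

\begin{corollary}\label{openness}
If $\OO$ is small enough, the map
\[
\mathcal P:\OO\to\R^2\times C^\infty(\overline B_2),\qquad\mathcal P(c,h)=(c,S_{c,h}),
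\]
is open.
\end{corollary}
\begin{proof}
By Lemma \ref{linearisation}, we can shrink $\OO$ so that Proposition \ref{right inverse} applies at each of its points. The derivative of $\mathcal P$ is $(\dot c,v)\mapsto(\dot c,\,D_cS\,\dot c+Rv)$. It has the smooth tame right inverse $(\dot c,\varphi)\mapsto(\dot c,\,G(\varphi-D_cS\,\dot c))$. Now apply Theorem \ref{nash moser}.
\end{proof}

From here on $\OO$ is fixed.

\subsection{Diffeomorphisms Near the Identity}
For these a single sector is enough, and the size of the invariant disc can be fixed in advance.

\begin{proof}[Proof of Theorem \ref{local theorem}]
Take $\kappa=1$ and let $\bar u$ be the solution from Lemma \ref{base flow}. Fix $\eps>0$ so small that $(c,0)\in\OO$ for $c=(\eps,\eps)$. With $\phi$ as in \eqref{ansatz}, the pair $(g_\phi,u_\phi)$ tends to $(g_0,\bar u)$ in $C^\infty$ as $h\to0$ in $\HH$. So there is an open neighbourhood $\mathcal W$ of $0$ in $\HH$ for which these pairs lie in the given neighbourhood of $(g_0,\bar u)$.

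By Corollary \ref{openness}, the image of $\OO\cap(\R^2\times\mathcal W)$ under $\mathcal P$ is a neighbourhood of $\mathcal P(c,0)=(c,0)$. It therefore contains $(c,S_f)$ whenever $f$ is close enough to the identity. This gives $h\in\mathcal W$ with $(c,h)\in\OO$ and $S_{c,h}=S_f$. Lemma \ref{generating lemma} shows that $P_{c,h}|_\DD=f$, and Lemma \ref{gluing} shows that $(g_\phi,u_\phi)$ realises $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy theorem}]
By Theorem \ref{berger turaev}, the map $f$ in Theorem \ref{local theorem} can be chosen to have a positive Lyapunov exponent on a set $Y\subset\DD$ of positive area. Since $\eta\circ\iota=\iota\circ f$ and $\iota$ is a smooth embedding of a compact disc, $\eta$ has a positive Lyapunov exponent at every point of $\iota(Y)$.
\end{proof}

\subsection{Arbitrary Diffeomorphisms}
Here we factor $f$ and use one sector for each factor. The essential point is that the size of the factors we can handle does not depend on the number of sectors.

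\begin{proof}[Proof of Theorem \ref{universality theorem}]
By Corollary \ref{openness}, $\mathcal P(\OO)$ is a neighbourhood of $(0,0)$. Hence there are $\delta_1>0$ and a symmetric neighbourhood $\mathcal U$ of the identity in $\D_\mu(\DD)$ such that
\[
(c,S_{\tilde f})\in\mathcal P(\OO)\qquad\text{whenever }\abs c<\delta_1\text{ and }\tilde f\in\mathcal U.
\]
As $\D_\mu(\DD)$ is connected, we can write $f=f_{\kappa-1}\circ\dots\circ f_0$ for some $\kappa\geq1$ and some $f_j\in\mathcal U$.

Let $\eps>0$ be any number so small that $c=(\eps,\kappa\eps)$ satisfies $\abs c<\delta_1$. For each $j$ there is an $h_j$ with $(c,h_j)\in\OO$ and $S_{c,h_j}=S_{f_j}$. By Lemmas \ref{generating lemma} and \ref{gluing}, the resulting pair $(g_\phi,u_\phi)$ realises $f$.

It remains to estimate the metric. Recall that $\norm{h_j}_{C^3}\leq1$. From \eqref{conformal factor} we get $\norm{\rho-1}_{C^0}\leq C\kappa\eps$ and $\norm{\rho-1}_{C^1}\leq C\kappa$. Interpolating,
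\[
\norm{\rho-1}_{C^\alpha}\leq C\kappa\,\eps^{1-\alpha}.
\]
Since $\kappa$ depends only on $f$, this tends to zero with $\eps$.
\end{proof}

\section{The Flat Setting}\label{flat}
The conformal factors above are smooth but not analytic. The following proposition shows that flat metrics impose a restriction which is absent from Theorem \ref{universality theorem}.

\begin{proposition}\label{analytic}
Suppose that $g$ is flat and that $(g,u)$ realises a map $f\in\D_\mu(\DD)$ with a dense orbit. Then $\eta$ is real-analytic on $\iota(B_1)$. In particular, $f$ is not infinitely tangent to the identity at any fixed point in $B_1$.
\end{proposition}
\begin{proof}
The initial vorticity is continuous and invariant under $\eta$, so it is constant on $\iota(\DD)$. Hence $u(t)$ has constant vorticity on $\gamma(t)(\iota(B_1))$, and its components in flat coordinates are harmonic there.

Fix $x\in\iota(B_1)$. For $0\leq t\leq2\pi$ the point $\gamma(t)(x)$ stays a definite distance from the boundary of this moving disc. The components of $u(t)$ therefore extend holomorphically to a complex ball of fixed radius about $\gamma(t)(x)$, continuously in $t$. It follows that $\eta$ is analytic near $x$.

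If $f$ were infinitely tangent to the identity at a fixed point in $B_1$, then $\eta$ would be the identity on the connected set $\iota(B_1)$. This is incompatible with a dense orbit.
\end{proof}

\begin{remark}
Proposition \ref{analytic} does not rule out positive metric entropy for flat metrics. It shows that a chaotic invariant disc would have to carry a real-analytic period map, which cannot be produced by the compactly supported perturbations used here. Whether Theorem \ref{entropy theorem} holds with the flat metric itself is not settled by this paper.
\end{remark}

\end{document}
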